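# Rigidity and finiteness of the genus for strongly rational vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are only finitely many strongly rational vertex operator algebras whose central charge and number of irreducible modules are bounded above. This proves Höhn's conjecture that every genus is finite. In particular, there are finitely many holomorphic vertex operator algebras of each central charge. We also prove the deformation rigidity conjecture for strongly rational vertex operator algebras. Neither theorem assumes unitarity.

## 1. Introduction

A vertex operator algebra (VOA) is *strongly rational* if it is simple, of CFT type, self-contragredient, rational and $C_2$-cofinite. We call it *holomorphic* if, in addition, it is its own only irreducible module.

The moonshine module [FLM] is holomorphic. So is the Barnes–Wall orbifold of central charge 32, whose automorphism group Shimakura [Sh] showed to be $2^{27}.E_6(2)$. The study of such VOAs is guided by an analogy with even unimodular lattices. The basic fact about lattices, which underlies both classification and mass formulas, is that each genus is finite. Höhn defined the genus of a VOA as the pair consisting of its module category and its central charge. He conjectured, for unitary VOAs, that each genus is finite [Hö, Conjecture 3.5]; see also [MR].

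**Theorem A.** *For any $c_0$ and $r$, there are, up to isomorphism, only finitely many strongly rational VOAs with central charge at most $c_0$ and at most $r$ irreducible modules.*

A *first-order deformation* of $V$ is a graded vertex algebra $\tilde V$ over $\mathbb C[\epsilon]/(\epsilon^2)$, free in each weight, with $\tilde V/\epsilon\tilde V=V$. Such deformations are classified by Huang's second cohomology [H4]. The next statement is the deformation rigidity conjecture [LQ].

**Theorem B.** *Every first-order deformation of a strongly rational VOA is trivial.*

**Corollary C.**

1. *There are finitely many holomorphic VOAs of each central charge $c$. Each is strongly generated by its conformal vector and its vectors of weight at most $c/4$.*
2. *There are countably many strongly rational VOAs. Each has a basis whose structure constants all lie in one number field.*

Thus the moonshine module and the Barnes–Wall orbifold belong to finite lists, and only finitely many automorphism groups of holomorphic VOAs occur in each central charge. We do not determine these lists. In particular, we do not prove uniqueness of the moonshine module.

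**Previous results.** Holomorphic VOAs are classified for $c\le16$ [DM], and for $c=24$ with $V_1\ne0$ (see [LS]). Strongly rational VOAs with central charge and effective central charge one were classified recently [GR, X]. For the finer notion of hyperbolic genus there is a mass formula [Mo, MR]. Möller and Rayhaun [MR] deduce finiteness of certain genera from the holomorphic case, which is still listed as a conjecture in [CC]. To my knowledge, finiteness was not known for holomorphic VOAs of any central charge $c\ge24$.

Theorem B was known for affine VOAs of positive integral level [LQ] and for Virasoro minimal models [BN, PR]. The analogous statement one cohomological degree lower, that derivations are inner, appears in [Han]; we do not use it.

**Method.** Theorem B is proved in §§3–4. We use a low-degree part of the chiral chain complex [BD] of an elliptic curve. Van Ekeren and Heluani [EH] studied this complex and trace functionals on it, and proved finiteness of its first homology under additional hypotheses. We obtain the finiteness we need by adapting Li's proof that regularity implies $C_2$-cofiniteness [L1]. The obstruction to triviality then vanishes because $E_2$ is not modular.

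In §5 we bound the weight spaces and generators uniformly in a genus, using Wronskians as in [MMS]. In §6 we combine these bounds with Theorem B by an open-orbit argument in the style of [NR].

## 2. Conventions and quoted results

Graded vertex algebras are $\mathbb Z_{\ge0}$-graded, with grading operator $H$ and translation operator $T$. Write $Y(a,t)=\sum a_{(n)}t^{-n-1}$. For a Laurent series $f$ put $a(f)=\operatorname{Res}_t f(t)Y(a,t)$ and $f^{[j]}=f^{(j)}/j!$. Then

$$(Ta)(f)=-a(f'),\qquad [a(f),b(g)]=\sum_{j\ge0}(a_{(j)}b)(f^{[j]}g). \tag{2.1}$$

Basic facts on vertex algebras and intertwining operators are in [FHL, LL]. For strongly rational $V$ we use the following.

**(Q1)** Every weak $V$-module is a direct sum of irreducible ordinary modules [ABD]. The central charge and the conformal weights are rational [DLM].

**(Q2)** For any graded vertex algebra, $Y[a,z]=Y(e^{zH}a,e^z-1)$ is a vertex algebra structure with translation operator $T+H$. For $V$ it is isomorphic to the original structure. If $v$ has weight $k$ in the new grading, then $\operatorname{tr}_V Y(v,1)q^{L_0-c/24}$ is a weakly holomorphic modular form of weight $k$ on a congruence subgroup [Z, DLN].

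**(Q3)** The $V$-modules form a modular tensor category. The vector of irreducible characters transforms under a representation of $SL_2(\mathbb Z)$ whose $S$-matrix is, up to sign, the normalized $S$-matrix of this category [Z, H3].

**(Q4)** There are finitely many modular tensor categories of each rank [BNRW].

Two further theorems of Huang, (Q5) and (Q6), are stated in §5.

## 3. Cocycles on the projective line

In §§3–4, $V$ is strongly rational and $\tilde V$ is a first-order deformation. Let $W$ be $V$ or $\tilde V$, regarded as a vertex algebra over $\mathbb C$. It acts on $V$. A bar denotes the image in $V$.

### 3.1 Relations and cocycles

Write $[a,f,m]$ for $a\otimes f\otimes m\in W\otimes\mathbb C((t))\otimes V$, and put $d[a,f,m]=a(f)m$. A kernel $K\in\mathbb C[[s,t]][s^{-1},t^{-1},(s-t)^{-1}]$ has three Laurent expansions:

$$\sum_j K^0_j(t)(s-t)^j,\qquad \sum_jK^1_j(s)t^j,\qquad \sum_jK^2_j(t)s^j.$$

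By (2.1) and the Borcherds identity, $d$ kills the finite sums

$$[Ta,f,m]+[a,f',m], \tag{T}$$

$$\sum_j[a_{(j)}b,K^0_j,m]-\sum_j[a,K^1_j,b_{(j)}m]+\sum_j[b,K^2_j,a_{(j)}m]. \tag{B}$$

We treat two cases together.

* **Case I.** There is one puncture, at $\infty$. Put $W=V$, $\varpi=t^{-1}$, and $J_w=t^{-2}\mathbb C[t^{-1}]$ for all $w\in\mathbb Z$.
* **Case II.** The punctures are $-1$ and $\infty$. Put $W=\tilde V$ and $\varpi=(1+t)/t^2$, and fix $k\ge1$. Let $J_w$ consist of the Laurent polynomials of degree at most $w-1-k$ and of order at least $w-1+k$ at $-1$.

Let $\mathfrak p=\varpi\,\mathbb C[t^{-1}]$. A statement holds *for deep $f$* if it holds for all $f\in\mathfrak p^l$, for some $l$. The integer $l$ may depend on the fields $a,b$ involved, but never on the vector $m$. In both cases $J_w$ contains all deep functions, and

$$J_w'\subset J_{w-1},\qquad J_wJ_{w'}\subset J_{w+w'-1},\qquad J_w\cap\mathbb C[t]=0. \tag{3.1}$$

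A *cocycle* is a linear functional $\beta$ on $\bigoplus_wW_w\otimes J_w\otimes V$ which, for homogeneous $a,b$, kills:

* (T) for $f\in J_{\operatorname{wt}a+1}$;
* (B) for $K=f(s)g(t)$ with $f\in J_{\operatorname{wt}a}$ and $g\in J_{\operatorname{wt}b}$;
* (B) for $K=f(s)g(t)/(s-t)$ with $f,g$ deep.

### 3.2 A cover of $W$

Let $\mathfrak a$ be the augmentation ideal of the commutative vertex algebra $\mathbb C[x_0,x_1,\dots]$, where $Tx_i=x_{i+1}$ and $\operatorname{wt}x_i=i$. Regard $\mathcal L=W\otimes\mathfrak a$ as a Lie conformal algebra. The operator $T$ is injective on $\mathfrak a$. Taking the component of highest $\mathfrak a$-weight shows that it is injective on $\mathcal L$. Hence $\mathcal L$ has a homogeneous $\mathbb C[T]$-basis $\{b_i\}$.

The Lie algebra of modes of $\mathcal L$ is $\mathfrak g=\bigoplus_i b_i\otimes\mathbb C[t^{\pm1}]$. Its enveloping vertex algebra is

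$$F=U(\mathfrak g)/U(\mathfrak g)\mathfrak g_+,\qquad \mathfrak g_+=\bigoplus_ib_i\otimes\mathbb C[t].$$

Setting $x_0=1$ and $x_i=0$ for $i>0$ gives a graded surjection $\pi:F\to W$. Put $I_0=\ker\pi$ and $I=\ker(F\to V)$, so that $I_0\subset I$.

**Lemma 3.1.** *For each cocycle $\beta$ there is $\hat\lambda\in F^*$ such that, for every $a\in F$, deep $f$, and all $m\in F$,*

$$\hat\lambda(a(f)m)=\beta[\pi a,f,\bar m]. \tag{3.2}$$

*Proof.* By (3.1), $\mathfrak n=\bigoplus_i b_i\otimes J_{\operatorname{wt}b_i}$ is a Lie subalgebra meeting $\mathfrak g_+$ trivially. By the Poincaré–Birkhoff–Witt theorem, $F$ is free over $U(\mathfrak n)$. Hence the sequence $\Lambda^2\mathfrak n\otimes F\to\mathfrak n\otimes F\to F$ is exact. The pullback of $\beta$ to $\mathfrak n\otimes F$ kills the image of the first map, by (B) for product kernels. It therefore comes from some $\hat\lambda\in F^*$. Together with (T), this proves (3.2) for $a\in\mathcal L$.

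Now take $K=f(s)g(t)/(s-t)$ with $f,g$ deep. For $a=b=\mathbf1$, relation (B) equals $-[\mathbf 1,fg,m]$. Every deep function is such a product $fg$, so (3.2) holds for $\mathbf1$.

Filter $F$ by $F^0=\mathbb C\mathbf1$ and $F^{n+1}=F^n+\mathcal L_{(-1)}F^n$. Suppose (3.2) holds on $F^n$, and let $a\in\mathcal L$ and $b\in F^n$. Both sides of (3.2) kill relation (B) formed in $F$. Since $a_{(j)}b\in F^n$ for $j\ge0$, they agree on every term except possibly $[a_{(-1)}b,fg,m]$. So they agree on that term too. ∎

### 3.3 Tame functionals

The following construction is a form of Li's regular representation [L1, L2]. For an $F$-module $M$, let $\mathcal D(M)$ consist of those $\lambda\in M^*$ such that $\lambda\circ a(f)=0$ for every $a\in F$ and deep $f$. Equivalently, $\lambda(Y(a,t)m)$ is a rational function with poles only at $0$ and the punctures, and its pole orders at the punctures are bounded independently of $m$.

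Call the elements of $\mathbb C[t^{-1},\varpi^{-1}]$ *admissible*. By (2.1), $\mathcal D(M)$ is stable under $\lambda\mapsto\lambda\circ a(h)$ for admissible $h$.

In Case I, the operators $\lambda\mapsto\lambda\circ a_{(n)}$ satisfy the opposite Borcherds identity, with all sums finite. Thus $\mathcal D(M)$ is a right module. The contragredient formula [FHL, §5.2; L2] turns any right $V$-module into a weak $V$-module, with $L_0$ given by the right action of $\omega_{(1)}$. By (Q1), that operator is locally finite.

In Case II, define

$$(a_n\lambda)(m)=\operatorname{Res}_{t=-1}(1+t)^n\lambda(Y(a,t)m).$$

By the residue theorem,

$$a_n\lambda=-\lambda\circ a(h_n), \tag{3.3}$$

where $h_n$ is any admissible function that agrees, to sufficiently high order, with $(1+t)^n$ at $-1$ and with $0$ at $\infty$.

These operators make $\mathcal D(M)$ an $F$-module. Indeed, locality shows that $(s-t)^l\varpi(s)^l\varpi(t)^l\lambda(Y(a,s)Y(b,t)m)$ is a Laurent polynomial for large $l$. So $\lambda(Y(a,s)Y(b,t)m)$ expands a rational function that is symmetric in $(a,s)$ and $(b,t)$. Its Laurent coefficients along $s=t$ are the functions $\lambda(Y(a_{(j)}b,t)m)$. Its three iterated expansions at $s=t=-1$ give the three terms of the Borcherds identity.

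In both cases, define

$$\mathcal N=\{\lambda\in\mathcal D(I):\ \lambda(r(f)F)=0\text{ for every }r\in I_0\text{ and deep }f\},$$

$$\mathcal H=\mathcal N\big/\{\gamma|_I:\gamma\in\mathcal D(F)\}.$$

By (2.1), $\mathcal N$ is a submodule of $\mathcal D(I)$. By (3.2), $\hat\lambda|_I\in\mathcal N$.

**Lemma 3.2.** *Let $\partial:F\to I$ be linear. Suppose that, for each $a\in F$, the commutator $[\partial,a(f)]$ is a finite sum of operators $r(hf^{[j]})$, where $r\in I_0$, the admissible function $h$, and $j$ are independent of $f$. Then $\lambda\circ\partial\in\mathcal D(F)$ for all $\lambda\in\mathcal N$.*

*Proof.* We have $\lambda(\partial a(f)m)=\lambda(a(f)\partial m)+\lambda([\partial,a(f)]m)$. Both terms vanish for deep $f$. ∎

The lemma applies to $\partial=r(h)$ with $r\in I_0$ and $h$ admissible. Therefore $I_0$ acts as zero on $\mathcal H$. So $\mathcal H$ is a right $V$-module in Case I and a weak $\tilde V$-module in Case II.

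### 3.4 Two consequences

Give $[a,t^{-j},m]$ the degree $\operatorname{wt}a+\operatorname{wt}m+j-1$, so that $d$ preserves degree.

**Proposition 3.3.** *Let $\beta$ be a cocycle in Case I. There are a nonzero polynomial $\varphi$ and $\nu\in V^*$ such that $\beta\circ\varphi(\deg)-\nu\circ d$ kills $[a,f,m]$ for every $a$, deep $f$, and all $m$.*

*Proof.* Lift $\omega$ to $\hat\omega\in F$. Since $[H,a(f)]=(Ha)(f)+(Ta)(tf)$, Lemma 3.2 applies to $H-\hat\omega_{(1)}$. Hence $\lambda\mapsto\lambda\circ H$ induces the locally finite operator $L_0$ on $\mathcal H$. So there are $\varphi\ne0$ and $\gamma\in\mathcal D(F)$ such that $\nu=\hat\lambda\circ\varphi(H)-\gamma$ vanishes on $I$. Regard $\nu$ as an element of $V^*$ and apply (3.2). ∎

Let $\psi_0\in V^*$ be the projection onto $V_0=\mathbb C\mathbf 1$.

**Proposition 3.4.** *Suppose that in Case II there is a cocycle satisfying*

$$\beta[\epsilon\mathbf1,g',m]=(g(-1)-g(\infty))\,\psi_0(m) \tag{3.4}$$

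*whenever $g\in\mathbb C[t^{-1}]$ and $g'\in J_0$. Then $\tilde V$ is trivial.*

*Proof.* We construct a derivation $\tilde V\to V$ taking $\epsilon\mathbf1$ to $\mathbf1$.

*Step 1: $\omega$ has a lift $\tilde\omega$ with $\tilde\omega_{(0)}=T$.* For any lift $\omega'\in\tilde V_2$ we have $\omega'_{(0)}-T=\epsilon D$, where $D$ is a derivation of $V$ of degree one. Put $y=D\omega\in V_3$. Then $-D=[D,L_0]=y_{(1)}$. Skew-symmetry gives $-y=y_{(1)}\omega\equiv3y$ modulo $TV$. Hence $y=Ty'$ for some $y'\in V_2$, and $D=y'_{(0)}$. Take $\tilde\omega=\omega'-\epsilon y'$.

*Step 2: $\tilde V$ is projective among weak $\tilde V$-modules.* Consider an extension $0\to M\to E\to\tilde V\to0$ with $\epsilon M=0$. Freeness of $\tilde V$ over $\mathbb C[\epsilon]/(\epsilon^2)$ gives $M\cap\epsilon E=0$. Thus $M$ embeds in the $V$-module $E/\epsilon E$, and (Q1) supplies a retraction. So $\operatorname{Ext}^1(\tilde V,M)=0$. For general $M$, apply this to $\epsilon M$ and $M/\epsilon M$.

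*Step 3: a translation-invariant class.* For $r\in I_0$ and $\lambda\in\mathcal N$, the functional $r_n\lambda$ has a canonical extension to $F$:

$$r_{[n]}\lambda=-\lambda\circ r(h_n)\in\mathcal D(F).$$

It vanishes for large $n$. Let $e=\epsilon\mathbf1\otimes x_0\in\mathcal L$. Then $e\in I$, while $Te$ and all $a_{(j)}e$ with $j\ge0$ lie in $I_0$. Define

$$\theta(\lambda)=(Te)_{[0]}\lambda=\lambda\circ e(h_0').$$

The function $h_0'$ is deep. Hence $\theta(\lambda)$ vanishes on $I$, and $\theta$ kills restrictions of elements of $\mathcal D(F)$. By (2.1), $\theta$ commutes with every $a_n$. We obtain a module map $\theta:\mathcal H\to\mathcal D(V)$. Its image contains $\psi_0$, by (3.2) and (3.4).

We have $a_n\psi_0=0$ for $n\ge0$. Thus $a\mapsto a_{-1}\psi_0$ is a module map $V\to\mathcal D(V)$, and it is injective because $V$ is simple. By Step 2, the composite $\tilde V\to V\to\mathcal D(V)$ lifts to $\mathcal H$. Represent the image of $\mathbf1$ by $\lambda\in\mathcal N$. Then $\theta(\lambda)=\psi_0$, and $\tilde\omega_0$ kills the class of $\lambda$.

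*Step 4: a translation operator.* Lift $\tilde\omega$ to $\hat\omega\in F$. The derivation $\partial=T-\hat\omega_{(0)}$ maps $F$ into $I_0$. By Lemma 3.2, the formula

$$\nabla\mu=\hat\omega_0\mu-\mu\circ\partial=-\mu\circ(\hat\omega(h_0)+\partial)$$

defines compatible operators on $\mathcal D(F)$ and $\mathcal N$. They induce $\tilde\omega_0$ on $\mathcal H$ and $L_{-1}$ on $\mathcal D(V)$. We have

$$[\hat\omega(h_0)+\partial,a(h_n)]=(Ta)(h_n)+(\hat\omega_{(0)}a)((h_0-1)h_n)+\sum_{j\ge1}(\hat\omega_{(j)}a)(h_0^{[j]}h_n).$$

All terms after the first have deep arguments. Therefore

$$a_n\nabla=\nabla a_n+na_{n-1},\qquad r_{[n]}\nabla=\nabla r_{[n]}+nr_{[n-1]}\quad(r\in I_0). \tag{3.5}$$

*Step 5: the derivation.* By Step 3, $\nabla\lambda=\gamma|_I$ for some $\gamma\in\mathcal D(F)$. By (3.5), the square-zero extension $F\oplus\mathcal D(F)$ is a vertex algebra with translation operator $T\oplus\nabla$ [LL, §4.8]. The zero mode of $\gamma$ is therefore a derivation $\delta:F\to\mathcal D(F)$, given by

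$$\delta(a)=-\sum_{n\ge0}\frac{(-\nabla)^n}{n!}\,a_n\gamma .$$

On restriction to $I$, the term $a_n\gamma$ becomes $\nabla a_n\lambda+na_{n-1}\lambda$, and the sum telescopes to zero. So $\delta$ takes values in $\mathcal D(V)$.

For $r\in I_0$ we have $r_n\gamma=r_{[n]}\nabla\lambda$ on all of $F$. The same telescoping gives $\delta(r)=0$.

Finally, take $r=Te$, so that $r_{n+1}=-(n+1)e_n$. Then

$$\delta(e)=\sum_{n\ge0}\frac{(-\nabla)^n}{(n+1)!}\bigl(\nabla r_{[n+1]}\lambda+(n+1)r_{[n]}\lambda\bigr)=r_{[0]}\lambda=\psi_0.$$

By (Q1), we may project $\mathcal D(V)$ onto the copy of $V$ generated by $\psi_0$. This gives a derivation $\tilde V\to V$ with $\epsilon\mathbf1\mapsto\mathbf1$, and hence $\epsilon a\mapsto\bar a$. Its degree-zero component has the same properties. The kernel of that component is a graded vertex subalgebra complementary to $\epsilon\tilde V$, which trivializes $\tilde V$. ∎

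## 4. Elliptic curves and the proof of Theorem B

Let $\mathcal R=\mathbb C[E_4,E_6]\subset\mathcal O=\mathbb C[[q]]$. Let $\zeta\in\mathcal R((z))$ and $\wp=-\zeta'$ be the Weierstrass functions of the lattice $2\pi i(\mathbb Z+\mathbb Z\tau)$. The ring $\mathcal A=\mathcal R[\wp,\wp']$ is free over $\mathcal R$ on $1,\wp,\wp',\wp'',\dots$. With $u=e^z$, put

$$P(u)=\zeta(z)+\frac{E_2}{12}z=\frac12+\frac1{u-1}+\sum_{n\ge1}\frac{q^n}{1-q^n}(u^{-n}-u^n). \tag{4.1}$$

Then $P(qu)=P(u)-1$. In two variables we write $u=e^{z_1}$ and $v=e^{z_2}$. The function

$$Z=\zeta(z_1-z_2)-\zeta(z_1)+\zeta(z_2)=P(u/v)-P(u)+P(v)$$

is elliptic in both variables. The coefficients of its three expansions lie in $\mathcal A$.

Put $C(W)=W\otimes\mathcal A\otimes V$. Form $d$, (T) and (B) using the structure $Y[\,\cdot\,,z]$, and write $a[f]=\operatorname{Res}_zf(z)Y[a,z]$. Let $B(W)\subset C(W)$ be the $\mathcal R$-span of (T), and of (B) for the kernels $f(z_1)g(z_2)$ and $f(z_1)g(z_2)Z$, where $f,g\in\mathcal A$. Write $C(W)_{\mathcal O}=C(W)\otimes_{\mathcal R}\mathcal O$, and let $B(W)_{\mathcal O}$ be the $\mathcal O$-span of $B(W)$ in it.

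**Lemma 4.1.** *The $\mathcal O$-module $C(V)_{\mathcal O}/B(V)_{\mathcal O}$ is the direct sum of a free module and a finitely generated module.*

*Proof.* The image of $d$ in $V\otimes\mathcal O$ is free, since $\mathcal O$ is a principal ideal domain. So it suffices to show that $\ker d/B(V)_{\mathcal O}$ is finitely generated. By (Q2) we may identify the square-bracket structure with the original one.

Set $E_4=E_6=0$, so that $\zeta=1/z$. We obtain graded vector spaces

$$B^0\subset C^0=V\otimes(\mathbb C\oplus z^{-2}\mathbb C[z^{-1}])\otimes V.$$

We claim that $\ker(d|_{C^0})=B^0$ in large degrees. Otherwise, choose a functional $\beta$ on $C^0/B^0$ that is nonzero on cycles of infinitely many degrees. Since $Z$ becomes $(z_1-z_2)^{-1}-z_1^{-1}+z_2^{-1}$, the functional $\beta$ restricts to a cocycle in Case I. Let $\beta'=\beta\circ\varphi(\deg)-\nu\circ d$ be as in Proposition 3.3. It kills $B^0$.

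For fixed $a,f,b$ and deep $g$, relation (B) gives

$$\beta'[a,f,b(g)m]=\beta'[b,g,a(f)m]+\sum_{j\ge0}\beta'[a_{(j)}b,f^{[j]}g,m]=0.$$

Thus $\beta'[a,f,\,\cdot\,]\in\mathcal D(V)$. Since $L_0$ is locally finite on $\mathcal D(V)$, this functional is supported in finitely many weights.

By $C_2$-cofiniteness, there is $n_0$ such that $V_n$ for $n>n_0$ is spanned by vectors $Ta$ and $a_{(-1)}b$ with $a,b$ of positive weight. Relation (T), and relation (B) for $K=g(z_2)Z$, lower the weight of such a first entry. Hence $C^0/B^0$ is spanned by the $[a,f,m]$ with $a$ in a homogeneous basis of $V_{\le n_0}$ and $f$ a monomial. Only finitely many of these pairs $(a,f)$ have $\beta'[a,f,\,\cdot\,]\ne0$. So $\beta'$ vanishes in large degrees. On cycles of degree $n$ it equals $\varphi(n)\beta$, a contradiction. This proves the claim.

Give $E_k$ degree $k$ and $z$ degree $-1$. Then $d$ and the relations are homogeneous. Filter $C(V)_{\mathcal O}$ by the degrees of its basis elements, ignoring coefficients. The leading part of a cycle is a cycle in $C^0\otimes\mathcal O$. In large degree, the claim shows that it is also the leading part of an element of $B(V)_{\mathcal O}$. Subtracting repeatedly moves every cycle into one fixed filtration piece, and this piece has finite rank. ∎

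Put $\psi(m)=\operatorname{tr}_VY(m,1)q^{L_0}$. Define an $\mathcal O$-linear functional on $C(V)_{\mathcal O}$ by

$$\Pi[a,f,m]=\psi(a[zf]m).$$

**Lemma 4.2.** *If $\xi\in C(V)_{\mathcal O}$ and $\epsilon\xi\in B(\tilde V)_{\mathcal O}$, then $\Pi(\xi)=0$.*

*Proof.* The field $\mathbb C((q))$ is flat over $\mathcal R$, and flat base change preserves intersections of submodules. We may therefore assume $\xi\in C(V)$ and $\epsilon\xi\in B(\tilde V)$.

Put $X(a,u)=Y(u^Ha,u)$. Choose a graded linear trivialization of $\tilde V$, and write the corresponding field of $a\in\tilde V$ as $X(\bar a,u)+\epsilon X_1(a,u)$. The identity

$$v^HY[a,z_1-z_2]b=Y(u^Ha,u-v)v^Hb \tag{4.2}$$

puts the Borcherds identity in the form

$$X\bigl(\operatorname{Res}_{z_1=z_2}h\,Y[a,z_1-z_2]b,\;v\bigr)=\operatorname{CT}_u\;h\,[X(a,u),X(b,v)]. \tag{4.3}$$

Here $h$ is rational in $u$ with poles only at $0,v,\infty$, and CT is the constant term. In each product of fields, $h$ is expanded with the variables decreasing in modulus from left to right. The same formula holds in $\tilde V$.

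We use this ordering convention inside traces as well. Consider three fields of the form $X$ or $X_1$, at points $y_1,y_2,y_3$ that are $u,v,1$ in some order. Their trace against $q^{L_0}$ lies in $\mathbb C[[y_2/y_1,\,y_3/y_2,\,qy_1/y_3]]$. So does the expansion of each of our kernels $K$ in the region $|y_1|>|y_2|>|y_3|>|qy_1|$. Hence the constant term in $u,v$ of their product is a well-defined element of $\mathcal O$. Denote it by $\langle K\cdots\rangle$, and use the same notation for two fields.

Moving a field from the right end of the trace to the left end replaces its variable $y$ by $y/q$. Since $K$ is elliptic, this does not change $\langle K\cdots\rangle$. By (4.1), the $q$-coefficients of $K$ are rational functions, so (4.3) can be applied coefficientwise. Only finitely many terms contribute to each power of $q$.

Define an $\mathcal R$-linear functional on $C(\tilde V)$ by

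$$\alpha[a,f,m]=\langle f\,X_1(a,u)X(m,1)\rangle.$$

It kills (T), because $X_1((T+H)a,u)=u\partial_uX_1(a,u)$. Abbreviate the fields of $a$ at $u$ by $A,A_1$, those of $b$ at $v$ by $B,B_1$, and $X(m,1)$ by $M$. By (4.3) and its $\epsilon$-coefficient, the values of $\alpha$ on the three sums in (B) are

$$\langle K\,([A_1,B]+[A,B_1])M\rangle,$$

$$\langle K\,A_1[B,M]\rangle=\langle K\,[A_1,B]M\rangle,$$

$$\langle K\,B_1[A,M]\rangle=-\langle K\,[A,B_1]M\rangle.$$

The first minus the second plus the third is zero. So $\alpha$ kills $B(\tilde V)$, and $\alpha(\epsilon\xi)=0$.

On the other hand, $X_1(\epsilon a,u)=X(a,u)$, and

$$\psi(a[fP]m)=\langle fP\,[A,M]\rangle=\langle f\,(P(u)-P(qu))\,AM\rangle=\alpha[\epsilon a,f,m].$$

Writing $\xi=\sum[a_i,f_i,m_i]$ and using (4.1), we get

$$\sum_i\psi(a_i[f_i\zeta]m_i)+\frac{E_2}{12}\,\Pi(\xi)=0.$$

Both the first sum and $\Pi(\xi)$ lie in the $\mathcal R$-span of $\psi(V)$. After multiplication by $q^{-c/24}$, both are algebraic over $\mathbb C(E_4,E_6)$ by (Q2). Since $E_2,E_4,E_6$ are algebraically independent, $\Pi(\xi)=0$. ∎

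**Proof of Theorem B.** By Lemma 4.2, there is an $\mathcal O$-linear functional on $\epsilon C(V)_{\mathcal O}+B(\tilde V)_{\mathcal O}$ which equals $\Pi$ on the first summand and zero on the second. The quotient of $C(\tilde V)_{\mathcal O}$ by this submodule is the module of Lemma 4.1. Its $\operatorname{Ext}^1$ into $\mathcal O$ is killed by $q^{k-1}$ for some $k\ge1$. So the functional extends to a map

$$C(\tilde V)_{\mathcal O}\to q^{1-k}\mathcal O.$$

Let $\beta_0$ be the coefficient of $q^0$ in this map. It is a $\mathbb C$-linear functional on $\tilde V\otimes\bar{\mathcal A}\otimes V$ that kills the relations, where

$$\bar{\mathcal A}=\mathcal A\otimes_{\mathcal R}\mathcal O/q^k\ \subset\ (\mathcal O/q^k)((z)).$$

Pass to Case II with this $k$ and $t=u-1$. A function $f\in\mathfrak p^k$, viewed as a function of $u$, vanishes to order $k$ at $0$ and $\infty$. The series $\sum_{n\in\mathbb Z}f(q^nu)$ is elliptic, has poles only on the lattice, and is congruent to $f$ modulo $q^k$. Hence $\mathfrak p^k\subset\bar{\mathcal A}$. For $w\ge0$ we have $J_w=u^{w-1}\mathfrak p^k$, so we can define

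$$\beta[a,u^{\operatorname{wt}a-1}f,m]=\beta_0[a,f,m].$$

By (4.2), this substitution carries the square-bracket relations (T) and (B) to the ordinary ones, with $K$ multiplied by $u^{\operatorname{wt}a-1}v^{\operatorname{wt}b-1}$. This gives the first two cocycle conditions.

For the third, (4.1) shows that $Z-(u/v-1)^{-1}$ is, modulo $q^k$, a finite $\mathcal O$-linear combination of products $h(u)h'(v)$ of rational functions with poles only at $0,1,\infty$. So, for deep $f,g$, the kernel $f(u)g(v)/(u-v)$ is congruent to a combination of the kernels defining $B(\tilde V)$. Thus $\beta$ is a cocycle.

Finally, the constant term of $\psi$ is $\psi_0$. For $g$ as in (3.4),

$$\beta[\epsilon\mathbf1,g',m]=\psi_0(m)\operatorname{Res}_{z=0}z\,\partial_zg=-\psi_0(m)\operatorname{Res}_{u=1}g\,\frac{du}u=\psi_0(m)\bigl(g|_{u=0}-g|_{u=\infty}\bigr).$$

This is (3.4), and Proposition 3.4 completes the proof. ∎

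## 5. Uniform bounds in a genus

Fix a modular tensor category $\mathcal C$ with simple objects $X_i$, where $X_0$ is the unit. Fix a basis $\{\alpha\}$ of $\bigoplus_{i,j,k}\operatorname{Hom}(X_i\otimes X_j,X_k)$ that is compatible with the summands and contains the unit map $X_0\otimes X_0\to X_0$. Let $R$ be its size, and put

$$\kappa=(R^2-1)/2.$$

A *realization* is a strongly rational VOA $V$ together with a ribbon equivalence from $\mathcal C$ to its module category. It gives irreducible modules $M_i$ with $M_0=V$, and a basis $\{\mathcal Y_\alpha\}$ of the intertwining operators among them.

Put $M=\bigoplus_iM_i$. Write $M_{[h]}$ for its weight spaces and $M'$ for its graded dual. All weights lie in $\frac1e\mathbb Z$, where $e$ depends only on the twists of $\mathcal C$. Write $\mathcal Y(a)=\mathcal Y(a,1)$, and let $\mathcal Y^p(a)b$ be the weight-$p$ component of $\mathcal Y(a)b$.

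Identify $M$ with $M'$. Skew-symmetry and adjunction [FHL, §§5.4–5.5] give an intertwining operator from $M\times M$ to $V$ with

$$\mathcal Y^0(a)b=\langle e^{L_1}e^{\pi iL_0}a,\;e^{L_1}b\rangle\,\mathbf1. \tag{5.1}$$

This pairing is nondegenerate on each $M_{\le h}$.

**Lemma 5.1.** *Let $U\ne0$ be a space of multivalued holomorphic functions on $\mathbb P^1\setminus\{0,1,\infty\}$, stable under monodromy, with $\dim U\le R^2$. Suppose its elements have Puiseux expansions of order at least $\rho_0,\rho_1,\rho_\infty$ at the three punctures. Then $\rho_0+\rho_1+\rho_\infty\le\kappa$.*

*Proof.* Let $n=\dim U$. Monodromy multiplies the Wronskian of $U$ by constants. Its logarithmic differential is therefore rational, so its orders on $\mathbb P^1$ sum to zero. These orders are at least $n\rho_0-\binom n2$, $n\rho_1-\binom n2$ and $n\rho_\infty+\binom n2$ at the punctures, and are nonnegative elsewhere. ∎

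### 5.1 Four-point functions

Take $w_1,w_2,w_3\in M$ and $w_4\in M'$, of weights $h_1,\dots,h_4$ with sum $\Sigma$. Their *channel coefficients of level $p$* are the following numbers, indexed by composable pairs $(\alpha,\beta)$:

$$\langle w_4,\mathcal Y_\alpha(w_1)\mathcal Y_\beta^p(w_2)w_3\rangle,\quad \langle w_4,\mathcal Y_\alpha(\mathcal Y^p_\beta(w_1)w_2)w_3\rangle,\quad \langle w_4,\mathcal Y_\alpha(w_2)\mathcal Y^p_\beta(w_1)w_3\rangle.$$

Multiply them respectively by

$$z^{p-h_2-h_3},\qquad(1-z)^{p-h_1-h_2}z^{h_4-h_3-p},\qquad z^{h_4-h_2-p},$$

and sum over $p$. Convergence, associativity and commutativity of intertwining operators [H1, H3] give the following.

**(Q5)** These three vector-valued series converge near $0,1,\infty$ respectively. They continue to multivalued holomorphic functions on $\mathbb P^1\setminus\{0,1,\infty\}$. They are related by constant invertible matrices, given by the associator and braiding of $\mathcal C$.

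Their monodromy thus depends only on $\mathcal C$ and $h_1,\dots,h_4$. So Lemma 5.1 applies to the span of the components of any linear combination of such functions with fixed weights, *even if they come from different realizations*. If a nonzero combination starts at levels $p_0,p_1,p_\infty$ in the three channels, then

$$p_0+p_1+p_\infty\le\Sigma+\kappa. \tag{5.2}$$

**Lemma 5.2.**

1. *All weights of $M$ are at least $-\kappa$.*
2. *Every channel coefficient is a linear combination of those of level at most $(\Sigma+\kappa)/3$. The scalars are independent of the realization and of the vectors of the given weights.*
3. $(\dim M_{[h]})^2\le R\,\dim M_{\le4h+3\kappa}$.

*Proof.* (1) Let $h$ be the least weight. By (5.1), some four vectors of weight $h$ have a nonzero coefficient in the second channel. Then (5.2) gives $3h\le4h+\kappa$.

(2) By (1), there are finitely many coefficients of level at most $(\Sigma+\kappa)/3$. By (5.2), they have no common kernel on the space of all linear combinations. So they span its dual.

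(3) Suppose a tensor $\sum w_2\otimes w_3\in M_{[h]}\otimes M_{[h]}$ is killed by every $\mathcal Y^p_\beta$ with $p\le4h+3\kappa$. Take $h_1\le h$ and $h_4=h$. By (1) and (5.2), all its four-point functions vanish. The vacuum coefficient in the second channel, together with (5.1), then shows that the tensor is zero. ∎

**Proposition 5.3.** *Among realizations with $c\le c_0$, there are only finitely many possibilities for $c$ and for the array $(\dim M_{i,[h]})_{i,h}$.*

*Proof.* By (Q3), $\mathcal C$ and $c$ determine the modular representation on characters, up to the sign of the $S$-matrix. The relation $(ST)^3=S^2$ then determines $c$ modulo 4.

The quotient of the upper half-plane by $\Gamma(2)$ is a thrice-punctured sphere, with local parameter $q^{1/2}$ at each cusp. By Lemma 5.1, a nonzero linear combination of character vectors for one such representation has $q$-order at most $\kappa/6$. In particular $-\kappa-c/24\le\kappa/6$. So $c$ takes finitely many values.

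Fix $c$ and the sign, and put $h_0=c/24+\kappa/6$. The same order bound shows that every $\dim M_{i,[h]}$ is a fixed linear combination of those with $h\le h_0$. Let $D=\max_{h\le h_0}\dim M_{[h]}$. Lemma 5.2(3) gives $D^2\le CD$, with $C$ independent of the realization. Hence $D$ is bounded. ∎

### 5.2 Two-point functions at half-periods

Let $\mathcal U(u)$ be Huang's coordinate-change operator. It is $(2\pi iu)^{L_0}$ times the exponential of a fixed linear combination of the $L_k$ with $k\ge1$. For $v,w\in M_{[n]}$ and $u=e^{2\pi iz}$, consider

$$G_{\alpha\beta}(z,\tau)=\operatorname{tr}_M\mathcal Y_\alpha(\mathcal U(u)v,u)\,\mathcal Y_\beta(\mathcal U(1)w,1)\,q^{L_0-c/24}.$$

We use the convergence, genus-one duality and modular invariance theorems of [H2].

**(Q6)** These series converge for $1<|u|<|q|^{-1}$. They extend to multivalued holomorphic functions on $z\notin\mathbb Z+\mathbb Z\tau$. Their span is stable under monodromy, under lattice translations of $z$, and under

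$$G\mapsto(\gamma_3\tau+\gamma_4)^{-2n}\,G\Bigl(\frac z{\gamma_3\tau+\gamma_4},\frac{\gamma_1\tau+\gamma_2}{\gamma_3\tau+\gamma_4}\Bigr),\qquad \begin{pmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{pmatrix}\in SL_2(\mathbb Z).$$

Near $z=0$, each branch is a Puiseux series in $z$ whose coefficients are traces over $M$ of single intertwining operators against $q^{L_0-c/24}$.

Put $\ell=c/8+3\kappa/2$.

**Proposition 5.4.** *Let $0\ne v\in M_{[n]}$ be a Virasoro primary vector. Then $\langle b',\mathcal Y_\alpha(v)a\rangle\ne0$ for some $\alpha$ and homogeneous $a,b'$ with*

$$\operatorname{wt}a+\operatorname{wt}b'\le n/2+\ell.$$

*Proof.* Let $s$ be the least value of $\operatorname{wt}a+\operatorname{wt}b'$ for a nonzero coefficient. Choose $w\in M_{[n]}$ with $\langle v,w\rangle\ne0$. Since $\mathcal U(u)v=(2\pi iu)^nv$, we have

$$G_{\alpha\beta}=\sum_{i+j\ge s}g_{ij}\,q^{i-c/24}u^{i-j},$$

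where $i,j$ are weights of $M$. At the two half-periods $u=\pm q^{-1/2}$, every such function has $q$-order at least $s/2-c/24$.

Now consider the third half-period, $z=1/2$. For $\operatorname{Im}\tau>1$, the expansion at $z=0$ converges on $0<|z|<1$. By Lemma 5.2(1), its coefficients have $q$-order at least $-\kappa-c/24$. The same bound therefore holds at $z=1/2$.

Some function is nonzero at $z=1/2$. Indeed, take the trace over $V$, with first operator (5.1) and second operator given by $\mathcal Y(w,x)\mathbf1=e^{xL_{-1}}w$. By (5.1), the primary vector $v$ pairs trivially with vectors of lower weight. So the coefficient of $q^{-c/24}$ is a nonzero multiple of $u^n(u-1)^{-2n}$, which does not vanish at $u=-1$.

Restrict the span of the $G_{\alpha\beta}$ to each of the three half-periods, and divide by $\eta(\tau)^{4n}$. By (Q6), $SL_2(\mathbb Z)$ permutes the three resulting spaces in weight zero, and $\Gamma(2)$ preserves each of them. They are therefore the expansions at the three cusps of one space as in Lemma 5.1. In the parameter $q^{1/2}$, that lemma gives

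$$2\Bigl(s-\frac c{12}-\frac n3\Bigr)+\Bigl(-2\kappa-\frac c{12}-\frac n3\Bigr)\le\kappa.$$

This is $s\le n/2+\ell$. ∎

Choose homogeneous bases of the $M_i$. Below, $a,b$ denote basis vectors and $b'$ denotes a dual basis vector. The *elementary vectors* of weight $n$ are

$$L_{-k}a\quad(k\ge1,\ \operatorname{wt}a=n-k),\qquad \mathcal Y^n_\alpha(a)b\quad(\operatorname{wt}a+\operatorname{wt}b\le n/2+\ell).$$

The *elementary covectors* on $M_{[n]}$ are

$$b'\circ L_k\quad(k\ge1,\ \operatorname{wt}b'=n-k),\qquad\langle b',\mathcal Y_\alpha(a)\,\cdot\,\rangle\quad(\operatorname{wt}a+\operatorname{wt}b'\le n/2+\ell).$$

**Corollary 5.5.** *The elementary vectors span $M_{[n]}$, and the elementary covectors span its dual.*

*Proof.* Let $v$, in $M$ or in $M'\cong M$, be annihilated by one of these families. Then $v$ is primary. Moreover, all three-point coefficients with $v$ in one particular slot vanish when the other two weights sum to at most $n/2+\ell$. Skew-symmetry and adjunction move $v$ to any other slot. On the remaining two vectors they introduce only scalars and powers of $L_1$, which do not increase weights. Proposition 5.4 now gives $v=0$. ∎

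## 6. Proof of Theorem A

By (Q4) and Proposition 5.3, we may fix $\mathcal C$, $c$ and all $\dim M_{i,[h]}$. Let $\mathcal X$ be the set of isomorphism classes of such realizations equipped with homogeneous bases, where $\mathbf1$ is the basis of $V_0$. Write $V_x$ for the VOA of $x\in\mathcal X$.

The matrix entries of the $\mathcal Y_\alpha$ and the $L_k$ are functions on $\mathcal X$. Let $A_{\le n}$ be the algebra of functions generated by the entries involving only weights at most $n$. Define $A_{<n}$ similarly. These algebras are finitely generated. Put $N=\max(0,2\ell+2\kappa)$.

**Lemma 6.1.** *Let $n>N$. Suppose each of $w_1,w_2,w'$ is either a basis (co)vector of weight less than $n$ or an elementary (co)vector of weight $n$. Then $\langle w',L_kw_1\rangle$ and $\langle w',\mathcal Y_\alpha(w_1)w_2\rangle$ belong to $A_{<n}$.*

*Proof.* The constituents $a,b,b'$ of an elementary (co)vector have weight less than $n$, because $n/2+\ell+\kappa<n$. We use the Ward identities

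$$[L_k,\mathcal Y(a,z)]=z^{k+1}\partial_z\mathcal Y(a,z)+\sum_{j\ge0}\binom{k+1}{j+1}z^{k-j}\mathcal Y(L_ja,z),$$

$$\mathcal Y(L_{-k}a,z)=\sum_{j\ge0}\binom{1-k}j\Bigl((-z)^jL_{-k-j}\mathcal Y(a,z)-(-z)^{1-k-j}\mathcal Y(a,z)L_{j-1}\Bigr).$$

On homogeneous matrix coefficients, $\partial_z$ contributes a known scalar. The term $\mathcal Y(a,z)L_{-1}$ in the second identity can be rewritten using the first.

Apply a weight-lowering Virasoro operator to an elementary (co)vector. By the first identity and the Virasoro relations, the result is an $A_{<n}$-linear combination of basis (co)vectors. This proves the assertion about $L_k$ for $k\ne0$.

For $\mathcal Y_\alpha$, use induction on the number of entries of weight $n$. Suppose first that one of these entries is elementary of Virasoro type. The Ward identities replace its raising operator by scalars and lowering operators. This reduces the number of entries of weight $n$.

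Otherwise, one entry is elementary of the second type. The expression is then a channel coefficient with $\Sigma\le5n/2+\ell$. By Lemma 5.2(2), it is a fixed linear combination of channel coefficients of level

$$p\le(5n/2+\ell+\kappa)/3<n.$$

Insert a basis of $M_{[p]}$. Each such coefficient becomes a sum of products of two three-point coefficients, each with fewer entries of weight $n$. This completes the induction.

The pairing of an elementary covector with an elementary vector is one of the expressions already treated. This covers $L_0$. ∎

Give $\mathcal X$ the topology with basic open sets $\{f\ne0\}$, $f\in A_{\le N}$. This space is Noetherian, hence quasi-compact. It therefore suffices to show that the isomorphism class of $V_y$ is constant near each point $x$.

**Step 1: a family over a Noetherian local ring.** Let $(\Lambda,\mathfrak m)$ be the localization of $A_{\le N}$ at $x$, viewed as a ring of germs of functions on $\mathcal X$.

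For each weight $n>N$, use Corollary 5.5 to choose elementary vectors $p_j$ and covectors $p_i'$ that form bases at $x$. The determinant $\Delta=\det\langle p_i',p_j\rangle$ lies in $A_{<n}$ and is nonzero at $x$. Where $\Delta\ne0$, take the $p_j$ as a new basis of $M_{[n]}$. The dual basis consists of $A_{<n}[\Delta^{-1}]$-linear combinations of the $p_i'$. By Lemma 6.1, all the new structure constants in weights at most $n$ lie in $A_{<n}[\Delta^{-1}]$.

Perform these changes of basis successively. Then the germ of every structure constant lies in $\Lambda$. Each vertex algebra axiom involves only finitely many constants. So the constants of $M_0$ define a graded vertex algebra $\mathcal V$ over $\Lambda$, with $\mathcal V/\mathfrak m\mathcal V\cong V_x$.

**Step 2: truncations are locally constant.** Theorem B implies that $\mathcal V/\mathfrak m^j\mathcal V\cong V_x\otimes\Lambda/\mathfrak m^j$ for all $j$. To see this, use induction on the length of a quotient of $\Lambda$. If the family is trivial modulo a one-dimensional ideal $\mathbb C\delta$ with $\mathfrak m\delta=0$, its structure has the form $Y+\delta Y_1$. Then $Y+\epsilon Y_1$ is a first-order deformation, so $Y_1$ can be removed by a change of basis.

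Choose $m$ such that $V_x$ is strongly generated in weights at most $m$. Let $\mathbb A$ be the affine space of structure constants in weights at most $2m$. The group $G=\prod_{n=1}^{2m}GL((V_x)_n)$ acts on it. Step 1 gives a map $\phi$ from a neighbourhood of $x$ to $\mathbb A$.

A polynomial vanishing on the orbit $G\phi(x)$ pulls back to an element of $\bigcap_j\mathfrak m^j$, which is zero by Krull's theorem. The ideal of the orbit is finitely generated, and the orbit is open in its closure. Hence $\phi(y)\in G\phi(x)$ for all $y$ near $x$.

**Step 3: the truncation determines the vertex algebra.** For such $y$, identify the truncations of $V_x$ and $V_y$. Consider words $a^1_{(n_1)}\cdots a^l_{(n_l)}\mathbf1$ with $1\le\operatorname{wt}a^i\le m$. We claim that each word has the same vacuum coefficient in $V_x$ and $V_y$.

This is clear if all $n_i<0$. Otherwise, commute a nonnegative mode to the right. The commutators involve products $a_{(j)}b$ of generators with $j\ge0$. These are given by the same normally ordered polynomials in both algebras, since the calculation takes place in weights at most $2m$. Expanding their modes gives words with smaller $\sum\operatorname{wt}a^i$, and the grading leaves only finitely many terms. The claim follows by induction.

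Suppose a linear combination of words vanishes in $V_y$. By the claim, the corresponding vector of $V_x$ generates a submodule not containing $\mathbf1$. Since $V_x$ is simple, that vector is zero. So $V_x$ is a graded quotient of a vertex subalgebra of $V_y$. The two algebras have equal graded dimensions, so they are isomorphic as graded vertex algebras.

**Step 4: the conformal vectors agree.** Let $\omega,\omega'$ be the two conformal vectors on this graded vertex algebra. We have $(\omega'-\omega)_{(1)}\omega=0$, so skew-symmetry gives $\omega'-\omega=Tb$ with $b$ of weight one. Both VOAs are self-contragredient, so both operators $L_1,L_1'$ kill the weight-one space. Hence so does $L_1'-L_1=-2b_{(1)}$. Nondegeneracy of the invariant form gives $b=0$.

Thus $V_y\cong V_x$ as VOAs for all $y$ near $x$. This proves Theorem A. ∎

**Proof of Corollary C.** (1) Finiteness is the case $r=1$ of Theorem A. Here $\kappa=0$ and $\ell=c/8$. If $n>c/4$, then $n/2+\ell<n$. Corollary 5.5 therefore gives $V_n\subset C_2(V)+L_{-2}V$. So $\omega$ and $V_{\le c/4}$ generate the algebra $V/C_2(V)$, and hence strongly generate $V$.

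(2) Countability is immediate. Twisting $V$ by an automorphism of $\mathbb C$ preserves strong rationality, the number of irreducible modules, and $c\in\mathbb Q$. By Theorem A, the orbit in $\mathbb A$ from Step 2 has finitely many conjugates under $\operatorname{Aut}(\mathbb C)$. It is therefore defined over $\overline{\mathbb Q}$, and has a point over a number field $K$. In the corresponding basis, the vacuum coefficients in Step 3 lie in $K$. By simplicity, these coefficients determine all linear relations among words. So the $K$-span of the words is a $K$-form of $V$. ∎

## References

[ABD] T. Abe, G. Buhl, C. Dong, Rationality, regularity, and $C_2$-cofiniteness, *Trans. Amer. Math. Soc.* 356 (2004).

[BD] A. Beilinson, V. Drinfeld, *Chiral Algebras*, Amer. Math. Soc., 2004.

[BN] D. Butson, S. Nair, On the deformation theory of chiral quantizations, arXiv:2606.27341.

[BNRW] P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, Rank-finiteness for modular categories, *J. Amer. Math. Soc.* 29 (2016).

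[CC] S. Carpi, G. Codogni, Vertex operator algebras, partition functions and Teichmüller modular forms, arXiv:2605.26972.

[DLM] C. Dong, H. Li, G. Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, *Comm. Math. Phys.* 214 (2000).

[DLN] C. Dong, X. Lin, S.-H. Ng, Congruence property in conformal field theory, *Algebra Number Theory* 9 (2015).

[DM] C. Dong, G. Mason, Holomorphic vertex operator algebras of small central charge, *Pacific J. Math.* 213 (2004).

[EH] J. van Ekeren, R. Heluani, The first chiral homology group, arXiv:2103.06322.

[FHL] I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, *Mem. Amer. Math. Soc.* 104 (1993).

[FLM] I. Frenkel, J. Lepowsky, A. Meurman, *Vertex Operator Algebras and the Monster*, Academic Press, 1988.

[GR] T. Gannon, B. Rayhaun, Classification of rational $c=1$ vertex operator algebras and vertex operator superalgebras, arXiv:2609.00122.

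[Han] J. Han, Inner derivations and automorphism groups of vertex operator algebras, arXiv:2611.28814.

[Hö] G. Höhn, Genera of vertex operator algebras and three-dimensional topological quantum field theories, *Fields Inst. Commun.* 39 (2003); arXiv:math/0209333.

[H1] Y.-Z. Huang, Differential equations and intertwining operators, *Commun. Contemp. Math.* 7 (2005).

[H2] Y.-Z. Huang, Differential equations, duality and modular invariance, *Commun. Contemp. Math.* 7 (2005).

[H3] Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, *Commun. Contemp. Math.* 10 (2008).

[H4] Y.-Z. Huang, First and second cohomologies of grading-restricted vertex algebras, *Comm. Math. Phys.* 327 (2014).

[L1] H. Li, Some finiteness properties of regular vertex operator algebras, *J. Algebra* 212 (1999).

[L2] H. Li, Regular representations of vertex operator algebras, *Commun. Contemp. Math.* 4 (2002).

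[LL] J. Lepowsky, H. Li, *Introduction to Vertex Operator Algebras and Their Representations*, Birkhäuser, 2004.

[LQ] A. Linshaw, F. Qi, Deformation rigidity of some simple affine VOAs, arXiv:2601.12017.

[LS] C. H. Lam, H. Shimakura, 71 holomorphic vertex operator algebras of central charge 24, *Bull. Inst. Math. Acad. Sin.* 14 (2019).

[MMS] S. Mathur, S. Mukhi, A. Sen, On the classification of rational conformal field theories, *Phys. Lett. B* 213 (1988).

[Mo] Y. Moriwaki, Genus of vertex algebras and mass formula, *Math. Z.* 299 (2021).

[MR] S. Möller, B. Rayhaun, Equivalence relations on vertex operator algebras, I: Genus, arXiv:2408.07117.

[NR] A. Nijenhuis, R. Richardson, Cohomology and deformations in graded Lie algebras, *Bull. Amer. Math. Soc.* 72 (1966).

[PR] F. Popov, L. Rastelli, Vertex operator algebras in Lean: a formal library and its companion book, arXiv:2611.06616.

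[Sh] H. Shimakura, The automorphism group of the $\mathbb Z_2$-orbifold of the Barnes–Wall lattice vertex operator algebra of central charge 32, arXiv:1310.6832.

[X] S. Xu, Classification of strongly rational vertex operator algebras with central and effective central charge one, arXiv:2609.29489.

[Z] Y. Zhu, Modular invariance of characters of vertex operator algebras, *J. Amer. Math. Soc.* 9 (1996).
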